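\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumitem,geometry}
\usepackage[round]{natbib}

\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Sy}{{\mathbb S}}
\newcommand{\Ba}{{\mathbb B}}
\newcommand{\Acal}{{\mathcal A}}
\newcommand{\Fcal}{{\mathcal F}}
\newcommand{\Gcal}{{\mathcal G}}
\newcommand{\Scal}{{\mathcal S}}
\newcommand{\e}{{\varepsilon}}
\newcommand{\fdot}{{\,\cdot\,}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Uniqueness for polynomial diffusions on singular state spaces}
\author{Claude}
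\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove well-posedness of the martingale problem for degenerate diffusions with polynomial or real-analytic coefficients on arbitrary convex or semialgebraic domains, from every starting point, when the drift satisfies Fichera's condition. No ellipticity, boundary smoothness, Lipschitz square root or moment determinacy is assumed. A weighted version of the condition covers diffusions that hit the boundary, such as networks of Wishart processes that catalyze each other. Applied to the dual operators of probability measure-valued polynomial diffusions, the result gives well-posedness and the moment formula for degenerate mutation with common noise on singular type spaces. The proof rests on an energy estimate in a doubly orthogonal basis of analytic functions.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about uniqueness in law for polynomial diffusions, both finite dimensional and measure-valued, in situations where the computation of moments does not settle the matter.

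\citet{CLS:19} construct probability measure-valued polynomial diffusions over a type space $E$. They show that the law is unique if certain dual operators $L_k$, acting on functions on $E^k$, generate semigroups. They verify this for bounded operators, for bounded sampling without common noise when the mutation operator is known to be a generator, and for uniformly elliptic mutation on the line. If $E\subseteq\R^d$ has a boundary, the principal part of $L_k$ is a degenerate diffusion operator on a set with corners, and its diffusion matrix typically has no Lipschitz square root.

The same obstacle is present in finite dimension. Consider
\begin{equation}\label{eq:G}
\Gcal f=\frac12\tr(a\nabla^2f)+b^\top\nabla f
\end{equation}
on a closed set $E\subseteq\R^d$, with $a$ positive semidefinite on $E$ but not necessarily elsewhere. If $a$ is quadratic and $b$ affine, all solutions of the martingale problem with a given starting point have the same moments \citep{CKT:12,FL:16}. These moments may grow as fast as lognormal ones, and then they need not determine the law. \citet[Section~4]{FL:16} prove uniqueness when $a$ grows linearly on $E$, when $d=1$, and for certain triangular systems. \citet{KK:20} show that uniqueness can fail once jumps are allowed.

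The following special case of our main result replaces these structural assumptions by a boundary condition on the drift.

\begin{theorem}\label{T:intro}
Let $E\subseteq\R^d$ be convex or semialgebraic, and equal to the closure of its interior. Let $a$ and $b$ be real analytic near $E$, with $a\succeq0$ and
\begin{equation}\label{eq:growth}
\tr a(x)+2x^\top b(x)\le C(1+|x|^2)
\end{equation}
on $E$. Suppose that, for every $x\in E$ and every exterior normal $\xi$ at $x$,
\begin{equation}\label{eq:Fichera}
a(x)\xi=0\qquad\text{and}\qquad \Big(b(x)-\frac12\dv a(x)\Big)^\top\xi\le0 .
\end{equation}
Then the martingale problem for $\Gcal$ on $E$ is well-posed.
\end{theorem}

The first condition in \eqref{eq:Fichera} is necessary for existence. The second is the condition of \citet{F:60}, and says that $\Gcal$ is a divergence form operator plus an inward drift. The matrix $a$ may change rank in any way, the boundary may have edges and cusps, and the process may start at any of these singularities. The general result, Theorem~\ref{T:main}, replaces Lebesgue measure in \eqref{eq:Fichera} by a \emph{reference measure}. It thereby reaches diffusions that hit the boundary from the interior. On compact sets we show further that polynomials form a core and that the semigroup preserves smoothness (Theorem~\ref{T:compact}). This supplies the generation property of all the $L_k$, and hence well-posedness and the moment formula in the measure-valued case (Theorem~\ref{T:measure}).

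Earlier uniqueness results for degenerate operators depend on the geometry. On the whole space a smooth $a$ has a locally Lipschitz square root; see \citet[Section~5.2]{SV:79}, and \citet{LL:08} for Sobolev square roots. The theory of \citet{KN:67} and \citet{OR:73} concerns smooth or piecewise smooth boundaries. On simplices, orthants and manifolds with corners there are the results of \citet{E:76}, \citet{BP:03}, \citet{DP:06} and \citet{EM:13}. These allow less regular coefficients and weaker drifts than we do, but prescribe the way in which $a$ degenerates. Conditions of Fichera type are also used to keep the process away from the boundary, which gives uniqueness from interior points; see \citet{MPS:11} and \citet{GM:26}.

We avoid local boundary analysis altogether. The forward equation is expanded in functions that are orthogonal both for the reference measure and in a Hardy space, a device that goes back to \citet{B:50}. Analyticity makes the generator an almost banded matrix, whose entries at level $n$ have size $n^2$. This is too large for Carleman's criterion. However, the entries of size $n^2$ come from a symmetric nonpositive operator, for which two powers of $n$ cancel. This cancellation is the IMS localization formula \citep{CFKS:87}, and it is also what underlies the self-adjointness theorem for Stieltjes vectors \citep{N:65,MM:72}. An inward drift is banded on one side only, and we treat it with sharp truncations. A time change then makes the argument local, so the tails of the law play no role.

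We do not settle uniqueness for every polynomial diffusion. Drifts that are admissible but have no reference measure remain open; see Remark~\ref{R:open}.

Reference measures are introduced in Section~\ref{S:ref}, and the energy estimate is proved in Section~\ref{S:energy}. Section~\ref{S:main} contains the well-posedness theorems in finite dimension, and Section~\ref{S:measure} the measure-valued one. Section~\ref{S:ex} gives examples. A polynomial inequality is deferred to the appendix.

\subsection{Notation and basic definitions}

We fix a nonempty closed set $E\subseteq\R^d$, an open set $U\supseteq E$, and real-analytic maps $a\colon U\to\Sy^d$ and $b\colon U\to\R^d$ with $a\succeq0$ on $E$. Here $\Sy^d$ denotes the symmetric matrices and $\Sy^d_+$ the positive semidefinite ones. The operator $\Gcal$ is given by \eqref{eq:G}, and $\Gamma(f,g)=\nabla f^\top a\nabla g$. The constant $C$ may change from line to line.

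\begin{itemize}
\item $\Ba(x,\rho)$ is an open ball. The columns of $a$ are $a_1,\ldots,a_d$, and $\dv a$ is the vector with entries $\dv a_i$.

\item A vector $\xi$ is an \emph{exterior normal} at $x\in E$ if $\Ba(x+\e\xi,\e|\xi|)$ misses $E$ for some $\e>0$. A vector field $w$ is \emph{inward} if $w(x)^\top\xi\le0$ for all such $x$ and $\xi$, and \emph{tangent} if $w$ and $-w$ are inward. By the Bony--Brezis theorem, the forward flow of a Lipschitz inward field maps $E$ into itself; see \citet{B:69}.

\item A \emph{solution to the martingale problem} for $\Gcal$ is a continuous $E$-valued process $X$ such that $f(X_t)-\int_0^t\Gcal f(X_u)du$ is a martingale for all $f\in C^\infty_c(U)$. The problem is \emph{well-posed} if from each $x\in E$ there is a solution, unique in law.
\end{itemize}

\section{Reference measures}\label{S:ref}

\begin{definition}\label{D:ref}
A Radon measure $m$ on $E$ is a \emph{reference measure} for $\Gcal$ if the following conditions hold.
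\begin{enumerate}[label={\rm(M\arabic*)}]
\item\label{M1} There is a real-analytic map $\beta\colon U\to\R^d$ such that $\Scal f:=\frac12\tr(a\nabla^2f)+\beta^\top\nabla f$ satisfies
\[
\int g\,\Scal f\,dm=-\frac12\int\Gamma(f,g)\,dm,\qquad f,g\in C_c^\infty(U).
\]
\item\label{M2} For each compact $K\subseteq U$ there is a constant $C$ such that $\int\Gcal f\,dm\le C\int f\,dm$ for all smooth $f\ge0$ supported in $K$.
\item\label{M3} For each compact $K\subseteq E$ there are $C,r>0$ such that
\[
|p(x)|\le C\Big(\frac n\rho\Big)^r\Big(\int_{\Ba(x,\rho)}p^2\,dm\Big)^{1/2}
\]
for all $x\in K$, $\rho\in(0,1]$, $n\ge1$, and polynomials $p$ of degree at most $n$.
\end{enumerate}
\end{definition}

Condition \ref{M1} involves only the diffusion matrix, and $\Gcal$ itself need not be symmetric. By mollification, \ref{M1} extends to $f,g\in C^2(U)$ of which one has compact support, and \ref{M2} extends to $C^2$ functions. Taking $p=1$ in \ref{M3} shows that $m$ has support $E$.

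\begin{lemma}\label{L:PMP}
Suppose some Radon measure with support $E$ satisfies \ref{M2}. If $f\in C^2(U)$ has a local maximum over $E$ at $x$, then $\Gcal f(x)\le0$.
\end{lemma}

\begin{proof}
Assume $\Gcal f(x)=2\eta>0$. After subtracting $f(x)+|\fdot-x|^4$, we have $f(x)=0$ and $f<0$ elsewhere on $E\cap\overline\Ba(x,2\rho)$, for a small $\rho$. Let $\psi\ge0$ be smooth, supported in $\Ba(x,2\rho)$, and equal to one on $\Ba(x,\rho)$. Put $F=\psi\,(f+\e)_+^3$. For small $\e$, the set $E\cap\Ba(x,2\rho)\cap\{f>-\e\}$ lies in $\Ba(x,\rho)\cap\{\Gcal f\ge\eta\}$. On this set
\[
\Gcal F\ge3(f+\e)^2\Gcal f\ge\frac{3\eta}\e F,
\]
while $F$ and $\Gcal F$ vanish on the rest of $E$. Since $\int F\,dm>0$, this contradicts \ref{M2} as $\e\to0$.
\end{proof}

We next construct reference measures. The only geometric input is the following local form of a condition due to \citet{PP:86}.

\begin{definition}\label{D:cusp}
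The set $E$ has \emph{polynomial cusps} if for each compact $K\subseteq E$ there are $c\in(0,1]$, $\mu\ge1$ and $D\in\N$ with the following property. For every $x\in K$ there is a polynomial curve $\gamma$ of degree at most $D$ such that
\[
|\gamma(t)-x|\le t/c\quad\text{and}\quad\Ba(\gamma(t),ct^\mu)\subseteq E,\qquad 0<t\le1 .
\]
\end{definition}

A convex set with nonempty interior has polynomial cusps: take segments to an interior point. So does a semialgebraic or subanalytic set that is the closure of its interior. This is Corollary~6.6 of \citet{PP:86}, applied to the closure of $\operatorname{int}E\cap\Ba(0,R)$. The curves then stay in a bounded set, and Markov's inequality gives the bound on $|\gamma(t)-x|$.

Let $h_1,\ldots,h_\ell$ be nonzero polynomials, and $\theta_1,\ldots,\theta_\ell$ real numbers such that $\varrho=\prod_j|h_j|^{\theta_j}$ is locally integrable on $E$. We call an analytic vector field $w$ \emph{logarithmic} if $w^\top\nabla h_j=\kappa_jh_j$ for some analytic functions $\kappa_j$ on $U$, and we then set
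\[
\dv_\varrho w=\dv w+\sum_j\theta_j\kappa_j .
\]
The case $\ell=0$ is allowed. There $\varrho=1$ and every analytic field is logarithmic.

\begin{proposition}\label{P:ref}
Suppose $E$ has polynomial cusps and the columns of $a$ are tangent and logarithmic. Put $\beta_i=\frac12\dv_\varrho a_i$, and suppose $b-\beta$ is inward and logarithmic. Then $m=\varrho1_E\,dx$ is a reference measure for $\Gcal$.
\end{proposition}

\begin{proof}
Let $w$ be inward and logarithmic, and let $0\le f\in C_c^\infty(U)$. Choose $0\le\psi\in C_c^\infty(U)$ equal to one near the support of $f$, and let $\varphi_t$ be the flow of $\psi w$. Then $h_j\circ\varphi_t=h_j\exp(\int_0^t(\psi\kappa_j)\circ\varphi_u\,du)$. Together with Liouville's formula and $\varphi_t(E)\subseteq E$, this gives
\[
\int f\circ\varphi_t\,\exp\Big(\int_0^t\dv_\varrho(\psi w)\circ\varphi_u\,du\Big)dm=\int_{\varphi_t(E)}f\varrho\,dx\le\int f\,dm,\qquad t\ge0 .
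\]
Differentiating at $t=0$, we get
\begin{equation}\label{eq:div}
\int\big(w^\top\nabla f+f\dv_\varrho w\big)\,dm\le0 .
\end{equation}
If $w$ is tangent, equality holds, and it extends by linearity to all $f\in C_c^\infty(U)$. Applying this to the field $a_i$ and the function $g\,\partial_if$, and summing over $i$, gives \ref{M1}. In particular $\int\Scal f\,dm=0$, so \eqref{eq:div} with $w=b-\beta$ gives \ref{M2}. Condition \ref{M3} is Lemma~\ref{L:Nik}.
\end{proof}

\section{An energy estimate for the forward equation}\label{S:energy}

This section has its own setting. Let $K$ be a Borel subset of $[-e^{-2},e^{-2}]^d$ and $m$ a finite measure on $K$. Write $(\fdot,\fdot)$ and $\|\fdot\|$ for the inner product and norm of $H=L^2(m)$. Let $S$ and $V$ be differential operators of order at most two and one, respectively, whose coefficients are real and extend holomorphically to a neighborhood of the closed unit polydisc in $\mathbb C^d$. We assume that, for some constant $\kappa$,
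\begin{equation}\label{eq:SV}
(Sf,g)=(f,Sg),\qquad (Sf,f)\le0,\qquad (Vf,f)\le\kappa\|f\|^2
\end{equation}
for all $f,g$ that are smooth near $\overline K$. We also assume that there are $r>0$ and a Borel function $\varpi\colon K\to[1,\infty)$ such that
\begin{equation}\label{eq:Nik}
|p(x)|\le\varpi(x)(1+n)^r\|p\|,\qquad x\in K,
\end{equation}
for all $n\ge0$ and all polynomials $p$ of degree at most $n$.

\subsection{A doubly orthogonal decomposition}

Let $\Acal$ be the Hilbert space of real power series $f=\sum_\alpha f_\alpha x^\alpha$ with $\|f\|_\Acal^2=\sum_\alpha f_\alpha^2<\infty$. Let $\Lambda$ be the degree operator, $\Lambda x^\alpha=|\alpha|x^\alpha$. The norm of $\Acal$ is that of the Hardy space of the polydisc, so multiplication by a coefficient of $S$ or $V$ is bounded on $\Acal$. Therefore
\begin{equation}\label{eq:order}
\|Sf\|_\Acal\le C\|(1+\Lambda)^2f\|_\Acal,\qquad\|Vf\|_\Acal\le C\|(1+\Lambda)f\|_\Acal .
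\end{equation}
Let $J\colon\Acal\to H$ be the restriction map. We have $|x^\alpha|\le e^{-2|\alpha|}$ on $K$. By the Cauchy--Schwarz inequality, and after multiplying $m$ and $\varpi$ by constants,
\begin{equation}\label{eq:J}
\sup_K|f|\le C\|e^{-\Lambda}f\|_\Acal,\qquad\|Jf\|\le\|e^{-\Lambda}f\|_\Acal .
\end{equation}
Thus $J=Te^{-\Lambda}$ for a contraction $T$. In particular $J$ is compact and $\|e^\Lambda J^*\|\le1$. The range of $J$ contains the polynomials, so it is dense.

The singular value decomposition gives an orthonormal basis $(\phi_l)$ of $H$, an orthonormal basis $(f_l)$ of $(\ker J)^\perp$, and numbers $\sigma_l\in(0,1]$ such that $Jf_l=\sigma_l\phi_l$ and $J^*\phi_l=\sigma_lf_l$. We group the basis by the size of the singular values:
\[
H=\bigoplus_{n\ge0}H_n,\qquad H_n=\operatorname{span}\{\phi_l\colon e^{-n-1}<\sigma_l\le e^{-n}\}.
\]
Each $H_n$ is finite dimensional, and $\pi_n$ denotes the orthogonal projection onto it. For $v=\sum_lv_l\phi_l\in H_n$ we put $\widehat v=\sum_lv_l\sigma_l^{-1}f_l\in\Acal$, so that $J\widehat v=v$. The next lemma says that $\widehat v$ behaves like a polynomial of degree $n$.

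\begin{lemma}\label{L:basis}
The following hold with constants independent of $n$ and of $v\in H_n$.
\begin{enumerate}[label={\rm(\roman*)}]
\item\label{b1} $\|(1+\Lambda)^k\widehat v\|_\Acal\le C(1+n)^ke^n\|v\|$ for $k=1,2$.
\item\label{b2} $|\widehat v(x)|\le C\varpi(x)(1+n)^r\|v\|$ for $x\in K$.
\item\label{b3} Every $f\in\Acal$ equals $\sum_n\widehat{\pi_nJf}$ on $K$, with uniform convergence.
\end{enumerate}
\end{lemma}

\begin{proof}
\ref{b1}: By definition $\|\widehat v\|_\Acal\le e^{n+1}\|v\|$. Moreover $\widehat v=J^*\sum_lv_l\sigma_l^{-2}\phi_l$, whence $\|e^\Lambda\widehat v\|_\Acal\le e^{2n+2}\|v\|$. Use the first bound for the terms with $|\alpha|\le n$. For the other terms use the second bound and $(1+|\alpha|)^ke^{-|\alpha|}\le C(1+n)^ke^{-n}$.

\ref{b2}: Write $\widehat v=p+R$, where $p$ is the Taylor polynomial of degree $n$. Then $\|e^{-\Lambda}R\|_\Acal\le e^{-n-1}\|\widehat v\|_\Acal\le\|v\|$. By \eqref{eq:J}, $\sup_K|R|\le C\|v\|$ and $\|p\|\le2\|v\|$. Now apply \eqref{eq:Nik} to $p$.

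\ref{b3}: The series converges in $\Acal$ to the projection of $f$ onto $(\ker J)^\perp$. So it suffices to show that any $f\in\ker J$ vanishes at every point of $K$. Its Taylor polynomials satisfy $\|Jp_n\|=\|J(f-p_n)\|\le e^{-n}\|f\|_\Acal$. By \eqref{eq:Nik}, $f(x)=\lim_np_n(x)=0$ for $x\in K$.
\end{proof}

Define linear maps $S_{ij},V_{ij}\colon H_j\to H_i$ by $S_{ij}v=\pi_iJS\widehat v$ and $V_{ij}v=\pi_iJV\widehat v$. Since $\|\pi_iJ\|\le e^{-i}$, Lemma~\ref{L:basis}\ref{b1} and \eqref{eq:order} give
\begin{equation}\label{eq:blocks}
\|S_{ij}\|\le C(1+j)^2e^{-(i-j)},\qquad\|V_{ij}\|\le C(1+j)e^{-(i-j)},\qquad i\ge j .
\end{equation}
By \eqref{eq:SV} we have $S_{ji}=S_{ij}^*$, so the blocks of $S$ decay on both sides of the diagonal. We make no use of the size of $V_{ij}$ for $i<j$.

\subsection{The estimate}

Let $\nu$ be a signed measure on $K$ with $\int\varpi\,d|\nu|<\infty$, and write $\nu(f)=\int f\,d\nu$. Define $y_n(\nu)\in H_n$ by $(y_n(\nu),v)=\nu(\widehat v)$ for $v\in H_n$. Lemma~\ref{L:basis} yields
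\begin{equation}\label{eq:y}
\|y_n(\nu)\|\le C(1+n)^r\int\varpi\,d|\nu|,\qquad\nu(f)=\sum_n\big(y_n(\nu),\pi_nJf\big),\quad f\in\Acal .
\end{equation}
Hence, for $s\ge r+2$, the quantity
\[
\|\nu\|_{-s}^2=\sum_{n\ge0}(1+n)^{-2s}\|y_n(\nu)\|^2
\]
is finite. If it vanishes, then $\nu$ annihilates all polynomials, and so $\nu=0$.

\begin{proposition}\label{P:energy}
Let $(\nu_t)_{t\le T}$ be a measurable family of signed measures on $K$ with $\sup_{t\le T}\int\varpi\,d|\nu_t|<\infty$. Suppose that
\begin{equation}\label{eq:forward}
\nu_t(p)=\nu_0(p)+\int_0^t\nu_u(Sp+Vp)\,du
\end{equation}
for all polynomials $p$. Then, for each $s\ge r+2$,
\[
\|\nu_t\|_{-s}\le e^{C_st}\|\nu_0\|_{-s},\qquad t\le T,
\]
where $C_s$ does not depend on $T$ or on the family $(\nu_t)$.
\end{proposition}

\begin{proof}
Write $y_n(t)=y_n(\nu_t)$. The Taylor series of $\widehat v$ converges uniformly on $K$ together with its derivatives, so \eqref{eq:forward} holds with $\widehat v$ in place of $p$. By \eqref{eq:y}, $y_j$ is absolutely continuous and
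\[
\frac d{dt}(y_j,v)=\sum_{i\ge0}\big(y_i,(S_{ij}+V_{ij})v\big),\qquad v\in H_j .
\]
Put $I_n=\sum_{j\le n}\|y_j\|^2$. The last inequality in \eqref{eq:SV}, applied to $f=\sum_{j\le n}\widehat y_j$, gives $\sum_{i,j\le n}(y_i,V_{ij}y_j)\le\kappa I_n$. Therefore
\begin{equation}\label{eq:In}
\frac12\frac{dI_n}{dt}\le\sum_{j\le n}\sum_{i\ge0}(y_i,S_{ij}y_j)+\kappa I_n+\sum_{j\le n<i}\|V_{ij}\|\,\|y_i\|\,\|y_j\| .
\end{equation}

Let $w_n=(1+n)^{-2s}$ and $\Phi(t)=\|\nu_t\|_{-s}^2=\sum_n(w_n-w_{n+1})I_n(t)$. We integrate \eqref{eq:In} in time, multiply by $w_n-w_{n+1}\ge0$, and sum over $n$. By \eqref{eq:blocks}, the symmetry of $S$, \eqref{eq:y} and $s\ge r+2$, all sums converge absolutely and uniformly in time. The result is
\begin{equation}\label{eq:Phi}
\frac{\Phi(t)-\Phi(0)}2\le\int_0^t\Big(\sum_{i,j}w_j(y_i,S_{ij}y_j)+\kappa\Phi+\sum_{i>j}(w_j-w_i)\|V_{ij}\|\,\|y_i\|\,\|y_j\|\Big)du .
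\end{equation}
Symmetry of $S$ gives
\[
\sum_{i,j}w_j(y_i,S_{ij}y_j)=\sum_{i,j}\sqrt{w_iw_j}\,(y_i,S_{ij}y_j)+\sum_{i>j}\big(\sqrt{w_j}-\sqrt{w_i}\big)^2(y_i,S_{ij}y_j).
\]
The first sum on the right is nonpositive, because it is the limit of $(Sf,f)$ with $f=\sum_{j\le n}\sqrt{w_j}\,\widehat y_j$.

For $i=j+l$ with $l\ge1$ we have
\[
\sqrt{w_j}-\sqrt{w_i}\le\frac{sl}{1+j}\sqrt{w_j},\qquad w_j-w_i\le\frac{2sl}{1+j}\,w_j,\qquad w_j\le(1+l)^s\sqrt{w_iw_j}.
\]
The powers of $1+j$ cancel those in \eqref{eq:blocks}, and we get
\[
\big(\sqrt{w_j}-\sqrt{w_i}\big)^2\|S_{ij}\|+(w_j-w_i)\|V_{ij}\|\le C_s(1+l)^{s+2}e^{-l}\sqrt{w_iw_j}.
\]
For each $l$, the Cauchy--Schwarz inequality gives $\sum_j\sqrt{w_{j+l}w_j}\,\|y_{j+l}\|\,\|y_j\|\le\Phi$. Summing over $l$, we see that the integrand in \eqref{eq:Phi} is at most $C_s\Phi$. Since $\Phi$ is bounded on $[0,T]$, Gronwall's lemma finishes the proof.
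\end{proof}

\section{Existence and uniqueness in finite dimension}\label{S:main}

\subsection{Well-posedness}

\begin{theorem}\label{T:main}
Suppose $\Gcal$ has a reference measure. Then any two solutions to the martingale problem for $\Gcal$ with the same starting point have the same law. If in addition \eqref{eq:growth} holds on $E$, the martingale problem is well-posed.
\end{theorem}

Theorem~\ref{T:intro} follows from this and Proposition~\ref{P:ref} with $\varrho=1$. For polynomial diffusions \eqref{eq:growth} always holds.

\begin{proof}
\emph{Step 1: a local operator.} Fix $x_0\in E$. Translations and dilations preserve the hypotheses. So we may assume that $x_0=0$ and that $a$, $b$, $\beta$ extend holomorphically to a neighborhood of the closed unit polydisc. Set
\[
O=\Ba(0,e^{-2}),\qquad K=E\cap O,\qquad q(x)=e^{-4}-|x|^2,\qquad\chi=q_+^3\in C^2_c(U),
\]
and define
\[
S=q^3\Scal+\frac12\Gamma(q^3,\fdot),\qquad V=q^3\Gcal-S .
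\]
We check the assumptions of Section~\ref{S:energy} for the restriction of $m$ to $K$. By \ref{M1}, with $\chi g$ in place of $g$,
\[
(Sf,g)=-\frac12\int\chi\,\Gamma(f,g)\,dm .
\]
Thus $S$ is symmetric and nonpositive, and $(Sf,1)=0$. The operator $V$ is a vector field. Writing $F=f^2$ and using \ref{M1} again, we obtain
\begin{align*}
2(Vf,f)=\int\chi\,\Gcal F\,dm&=\int\big(\Gcal(\chi F)-F\,\Gcal\chi-\Gamma(\chi,F)\big)dm\\
&=\int\Gcal(\chi F)\,dm+\int F\,(2\Scal\chi-\Gcal\chi)\,dm .
\end{align*}
The function $\chi$ and its first two derivatives are bounded and vanish outside $O$. So \ref{M2} bounds the right-hand side by $C\|f\|^2$, which proves \eqref{eq:SV}. For $x\in K$ we have $\Ba(x,q(x))\subseteq O$. Hence \ref{M3} gives \eqref{eq:Nik} with $\varpi=Cq^{-r}$.

\emph{Step 2: uniqueness for $q^3\Gcal$.} Direct differentiation shows that
\begin{equation}\label{eq:Lyap}
q^3\Gcal(q^{-r})\le Cq^{-r}\quad\text{on }K .
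\end{equation}
Let $Y$ be a $K$-valued solution to the martingale problem for $q^3\Gcal$ with $Y_0=x$. Then $e^{-Ct}q(Y_t)^{-r}$ is a supermartingale, so $\E[\varpi(Y_t)]$ is locally bounded in $t$. The difference of the marginal laws of two such solutions therefore satisfies the hypotheses of Proposition~\ref{P:energy} with $\nu_0=0$, and so it vanishes. By conditioning on $Y_0$, the marginals are unique for every initial law on $K$. Theorem~4.4.2 of \citet{EK:86} now shows that the law of $Y$ is unique.

\emph{Step 3: time change.} Let $X$ be a solution for $\Gcal$ with $X_0=x\in K$. Let $\tau$ be its exit time from $O$, and put $A_t=\int_0^tq(X_u)^{-3}du$ for $t<\tau$. If $\tau_k$ is the first time that $q(X)\le1/k$, then \eqref{eq:Lyap} gives
\[
k^r\,\E\big[e^{-CA_{\tau_k}}1_{\{\tau_k<\infty\}}\big]\le q(x)^{-r}.
\]
Hence $A_{\tau-}=\infty$ on $\{\tau<\infty\}$. The same holds on $\{\tau=\infty\}$, since $q$ is bounded. Thus $Y=X\circ A^{-1}$ is defined for all times, and it is a $K$-valued solution for $q^3\Gcal$. As $A^{-1}(t)=\int_0^tq(Y_u)^3du$, the stopped process $X_{\fdot\wedge\tau}$ is a measurable function of $Y$. Its law is therefore determined by $x$.

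\emph{Step 4: patching.} We use the localization argument of \citet[Section~6.6]{SV:79}. Cover a compact subset of $E$ by finitely many sets $O$ as above, and let $\e$ be smaller than a Lebesgue number of the cover. Stop the process each time it has moved a distance $\e$. By Step~3, applied to regular conditional laws, the law of each piece that starts in the compact set is determined by its starting point. Path continuity prevents the stopping times from accumulating. So the law of $X$ is unique up to the exit time from any compact set, and hence unique.

\emph{Step 5: existence.} By Lemma~\ref{L:PMP}, $\Gcal$ satisfies the positive maximum principle on $E$. Theorem~4.5.4 of \citet{EK:86} gives a c\`adl\`ag solution with values in the one-point compactification of $E$. Since $\Gamma$ is a derivation, its paths are continuous \citep[Proposition~2]{BE:85}. Condition \eqref{eq:growth} says that $\Gcal(1+|x|^2)\le C(1+|x|^2)$, which rules out explosion.
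\end{proof}

\subsection{Cores and smoothness on compact state spaces}

\begin{theorem}\label{T:compact}
Let $E$ be compact. Suppose $\Gcal$ has a reference measure and that $a$, $b$, $\beta$ are polynomial maps, of any degree. Then the closure of $\Gcal$, defined on the polynomials, generates a Feller semigroup $(P_t)$ on $C(E)$. If $E$ has polynomial cusps, each $P_t$ maps $\{f|_E\colon f\in C^\infty(\R^d)\}$ into itself.
\end{theorem}

\begin{proof}
After a dilation, Section~\ref{S:energy} applies with $K=E$, $S=\Scal$, $V=\Gcal-\Scal$ and constant $\varpi$. Indeed, $2(Vf,f)=\int\Gcal(f^2)\,dm\le C\|f\|^2$. Suppose a signed measure $\nu$ annihilates $\lambda p-\Gcal p$ for all polynomials $p$. Then $\nu_t=e^{\lambda t}\nu$ solves \eqref{eq:forward}, and Proposition~\ref{P:energy} forces $\nu=0$ if $\lambda>C_{r+2}$. So $\lambda-\Gcal$ has dense range. Lemma~\ref{L:PMP} and the Hille--Yosida theorem \citep[Theorem~4.2.2]{EK:86} give the first assertion.

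Let $f$ be smooth. By Jackson's theorem there are polynomials $p_k$ of degree at most $k$ that converge to $f$ uniformly on $[-1,1]^d$, faster than any power of $1/k$. They are uniformly bounded on the cube, so $\|p_k\|_\Acal\le Ce^{ck}$ for some $c>0$. Thus
\[
\|\pi_nf\|\le\|f-p_k\|+Ce^{ck-n}.
\]
The choice $k=\lfloor n/(2c)\rfloor$ shows that $\|\pi_nf\|$ decays faster than any power of $1/n$. Any continuous function with this property equals $\sum_n\widehat{\pi_nf}$ on $E$. Indeed, the series converges uniformly by Lemma~\ref{L:basis}\ref{b2}, and $m$ has full support. It follows that $|\nu(f)|\le C\|\nu\|_{-s}$ for every signed measure $\nu$, with $C$ depending on $f$ and $s$.

For $v\in H_n$, the measures $\nu_t=(vm)P_t$ solve \eqref{eq:forward}, and $\|\nu_0\|_{-s}=(1+n)^{-s}\|v\|$. Proposition~\ref{P:energy} gives $|(v,P_tf)|\le Ce^{C_st}(1+n)^{-s}\|v\|$ for every large $s$. So $\|\pi_nP_tf\|$ also decays faster than any power, and $P_tf=\sum_n\widehat{\pi_nP_tf}$.

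Drop the terms with $n>k$, and replace the others by their Taylor polynomials of degree $2k$. By \eqref{eq:J} and Lemma~\ref{L:basis}\ref{b2}, the resulting polynomials converge to $P_tf$ uniformly on $E$, faster than any power of $1/k$. On a compact set with polynomial cusps, this property characterizes the restrictions of smooth functions \citep[Theorem~5.1]{PP:86}.
\end{proof}

\section{Polynomial diffusions on $M_1(E)$}\label{S:measure}

We return to the setting of \citet{CLS:19}, whose results we quote by their numbers in the 2018 preprint. Let $E\subseteq\R^d$ be compact, $M_1(E)$ the set of probability measures on $E$, and $D$ the space of polynomials restricted to $E$. The test functions are the polynomials in finitely many integrals $\langle g,\nu\rangle$ with $g\in D$. On them we consider
\[
Lp(\nu)=\big\langle B(\partial p(\nu)),\nu\big\rangle+\frac12\big\langle Q(\partial^2p(\nu)),\nu^2\big\rangle,
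\]
where $\partial_xp(\nu)$ is the derivative in the direction $\delta_x$, and
\begin{align*}
Bg(x)&=\Gcal g(x)+\int\big(g(z)-g(x)\big)\nu_B(x,dz),\\
Q(g\otimes g)(x,y)&=\frac12\alpha(x,y)\big(g(x)-g(y)\big)^2+\sum_{l=1}^NA_lg(x)A_lg(y),\qquad A_l=\tau_l^\top\nabla .
\end{align*}
The sampling rate $\alpha\in C(E^2)$ is symmetric and nonnegative. The finite kernel $\nu_B$ is weakly continuous in $x$. The common noise is given by polynomial vector fields $\tau_l$ with $\sum_l\tau_l\tau_l^\top\preceq a$ on $E$.

The $k$-th dual operator is the restriction to symmetric polynomials of $L_k=\Gcal_k+R_k$, where
\[
\Gcal_k=\sum_i\Gcal^{(i)}+\sum_{i<j}\sum_lA_l^{(i)}A_l^{(j)} .
\]
A superscript indicates the variable on which an operator acts. The operator $R_k$ is a bounded jump generator on $C(E^k)$. Under it each coordinate jumps according to $\nu_B$, and $x_i$ jumps to $x_j$ at rate $\alpha(x_i,x_j)/2$.

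\begin{theorem}\label{T:measure}
Suppose $\Gcal$ has a reference measure $m$, with $a$, $b$, $\beta$ polynomial. Suppose also that there are polynomials $\eta_l$ such that
\begin{equation}\label{eq:eta}
\int A_lf\,dm=-\int\eta_lf\,dm\qquad\text{for all smooth }f .
\end{equation}
Then the closure of each dual operator generates a Feller semigroup $(P^k_t)$, and the martingale problem for $L$ is well-posed. Its solution $X$ has continuous paths and satisfies
\[
\E\big[\langle g,X_T^k\rangle\mid\Fcal_t\big]=\langle P^k_{T-t}g,X_t^k\rangle
\]
for all $k\in\N$, $t\le T$ and symmetric $g\in C(E^k)$. The hypotheses hold in particular if $E$ has polynomial cusps and the polynomial maps $a$, $b$ satisfy \eqref{eq:Fichera}.
\end{theorem}

\begin{proof}
We claim that the product measure $m^k$ is a reference measure for $\Gcal_k$. The diffusion matrix of $\Gcal_k$ has diagonal blocks $a(x_i)$ and off-diagonal blocks $\sum_l\tau_l(x_i)\tau_l(x_j)^\top$. It is positive semidefinite on $E^k$ because $\sum_l\tau_l\tau_l^\top\preceq a$. By \eqref{eq:eta}, condition \ref{M1} holds with the operator
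\[
\sum_i\Scal^{(i)}+\frac12\sum_{i\ne j}\sum_l\big(A_l^{(i)}+\eta_l(x_i)\big)A_l^{(j)} .
\]
Condition \ref{M2} follows from Fubini's theorem and $\int A_l^{(i)}A_l^{(j)}f\,dm^k=\int\eta_l(x_i)\eta_l(x_j)f\,dm^k$ for $i\ne j$. Condition \ref{M3} follows by applying it in one variable at a time.

By Theorem~\ref{T:compact}, the closure of $\Gcal_k$ on the polynomials generates a Feller semigroup. So does that of its bounded perturbation $L_k$; see \citet[Theorem~1.7.1]{EK:86}. Since $L_k$ commutes with permutations of the coordinates, the semigroup preserves the symmetric functions, and the symmetric polynomials are a core for its restriction.

It remains to check the hypotheses of Theorem~5.6 in \citet{CLS:19}. On a compact type space, that theorem gives a continuous solution from every initial condition under three conditions: $B1=0$; each $A_l$ generates a strongly continuous group of positive isometries, with $D$ and $A_l(D)$ in its domain; and $B-\frac12\sum_lA_l^2$ satisfies the positive maximum principle. The first is clear. By \eqref{eq:eta}, the operators $\pm A_l$ and $\Gcal-\frac12\sum_lA_l^2$ satisfy \ref{M2}. Their diffusion matrices are positive semidefinite on $E$, so Lemma~\ref{L:PMP} applies to them. This gives the third condition. Applied to $-|\fdot-x-\e\xi|^2$, it also shows that $\tau_l$ is tangent. The flow of $\tau_l$ therefore preserves $E$, which gives the second condition. The moment formula and uniqueness follow from the generation property by Theorem~5.3, Remark~5.4 and Corollary~5.5 of the same paper.

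Finally, assume \eqref{eq:Fichera} and that $E$ has polynomial cusps. Then Lebesgue measure on $E$ is a reference measure, by Proposition~\ref{P:ref}. Each $\tau_l$ is tangent, since $(\tau_l^\top\xi)^2\le\xi^\top a\xi=0$. Hence \eqref{eq:div} gives \eqref{eq:eta} with $\eta_l=\dv\tau_l$.
\end{proof}

\section{Examples and applications}\label{S:ex}

\subsection{Convex state spaces}

On a convex set our method puts no restriction on the diffusion matrix beyond existence.

\begin{corollary}\label{C:convex}
Let $E$ be convex with nonempty interior, $a$ quadratic and $b$ affine. Suppose the martingale problem for $\Gcal$ has a solution from every point of $E$. Then, for every affine inward field $v$, the martingale problem for the polynomial operator
\[
f\mapsto\frac12\dv(a\nabla f)+v^\top\nabla f
\]
is well-posed. One may take $v=b$.
\end{corollary}

\begin{proof}
Let $\xi$ be an exterior normal at $x$. For $\lambda>0$ the function $\exp(\lambda\xi^\top(\fdot-x))$ attains its maximum over $E$ at $x$. Existence implies the positive maximum principle \citep[Lemma~2.3]{FL:16}, so $\lambda b(x)^\top\xi+\frac12\lambda^2\xi^\top a(x)\xi\le0$. As $\lambda$ is arbitrary, $a(x)\xi=0$ and $b(x)^\top\xi\le0$. Now apply Theorem~\ref{T:intro} to the drift $v+\frac12\dv a$.
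\end{proof}

\subsection{Catalytic networks of Wishart processes}

Let $E=(\Sy^n_+)^N$. For each $i$, let $\Sigma_i$ and $\Omega_i$ be affine maps from $E$ to $\Sy^n_+$, where $\Sigma_i$ does not depend on the $i$-th component. Let $M_i\in\R^{n\times n}$, and let $W^i$ be independent $n\times n$ matrix Brownian motions. Consider
\begin{equation}\label{eq:Wishart}
\begin{aligned}
dX^i&=\big(\delta_i\Sigma_i(X)+\Omega_i(X)+M_iX^i+X^iM_i^\top\big)dt\\
&\qquad+\sqrt{X^i}\,dW^i\sqrt{\Sigma_i(X)}+\sqrt{\Sigma_i(X)}\,(dW^i)^\top\sqrt{X^i}.
\end{aligned}
\end{equation}
This is a matrix analogue of the catalytic networks of \citet{DP:06}, in which each covariance matrix drives the volatility of the others. In the cyclic case $\Sigma_i(X)=X^{i+1}$ it is a polynomial diffusion with quadratic growth and no autonomous component. The criteria of \citet{FL:16} then do not apply.

\begin{corollary}
Suppose $\delta_i>n-1$ for all $i$, and $\Omega_i=0$ whenever $\delta_i<n+1$. Then \eqref{eq:Wishart} has an $E$-valued weak solution from every point of $E$, and it is unique in law.
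\end{corollary}

\begin{proof}
Use the trace inner product. The diffusion matrix is block diagonal, with $i$-th block $u\mapsto2(x_iu\Sigma_i+\Sigma_iux_i)$. Let $h_i=\det x_i$ and $\theta_i=(\delta_i-n-1)/2$ for those $i$ with $\delta_i<n+1$. Since $\theta_i>-1$, the density $\varrho$ is locally integrable on $E$.

Consider a field of the form $Mx_i+x_iM^\top$ in the $i$-th block, where $M$ is polynomial and does not depend on $x_i$. It is tangent, since exterior normals satisfy $\xi_ix_i=0$. Its divergence is $(n+1)\tr M$, and it multiplies $\det x_i$ by $2\tr M$. The columns of $a$ are of this form, with $M=2\Sigma_iu$. Hence the $i$-th block of $\beta$ is $\min(\delta_i,n+1)\Sigma_i$, and that of $b-\beta$ is
\[
(\delta_i-n-1)^+\Sigma_i+\Omega_i+M_ix_i+x_iM_i^\top .
\]
So $b-\beta$ is inward. It is logarithmic, because the first two terms vanish when $\delta_i<n+1$. Proposition~\ref{P:ref} and Theorem~\ref{T:main} apply.
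\end{proof}

For $n-1<\delta_i<n+1$ the boundary is attained already in the classical case of constant $\Sigma_i$; see \citet{B:91}.

\subsection{Random measures on a matrix interval}

Let $E=\{x\in\Sy^n\colon0\preceq x\preceq I\}$. Take a polynomial $\gamma$ that is nonnegative on $E$, polynomial maps $M_l$ with antisymmetric matrix values, a point $\bar x\in E$, and $\lambda\ge0$. Define
\[
\tau_l(x)=M_l(x)x-xM_l(x),\qquad a(x)u=\gamma(x)\big(xu(I-x)+(I-x)ux\big)+\sum_l\tr(\tau_l(x)u)\,\tau_l(x),
\]
and $b=\frac12\dv a+\lambda(\bar x-x)$. An exterior normal $\xi$ at $x$ commutes with $x$ and satisfies $x\xi(I-x)=0$. Thus \eqref{eq:Fichera} holds. Theorem~\ref{T:measure} gives a well-posed Fleming--Viot process on $E$ for every continuous sampling rate. The types are rotated by a nonlinear common noise, and the intensity $\gamma$ of the individual noise may vanish inside $E$ or on its boundary.

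\begin{remark}\label{R:open}
The reach of Proposition~\ref{P:ref} is visible at a flat boundary $\{x=0\}$, where the normal part of the generator is $\kappa(y)x\partial_x^2+\theta(y)\partial_x$. Existence requires only $\theta\ge0$. The proposition applies if $\theta\ge\kappa$, and also if $\theta$ is a positive constant multiple of $\kappa$. In both cases $\kappa$ may vanish. It does not apply if $\theta/\kappa$ is nonconstant and somewhere less than one. We do not know whether Corollary~\ref{C:convex} remains true for $\Gcal$ itself.
\end{remark}

\appendix

\section{A polynomial inequality}

The following inequality of Nikolskii type is proved by the method of \citet{PP:86}.

\begin{lemma}\label{L:Nik}
If $E$ has polynomial cusps and $\varrho$ is as in Section~\ref{S:ref}, then $m=\varrho1_E\,dx$ satisfies \ref{M3}.
\end{lemma}

\begin{proof}
Fix $K$, $x$, $\rho$, $n$ and $p$ as in \ref{M3}, and take $\gamma$ from Definition~\ref{D:cusp}. Put $T=c\rho/2$ and $t_0=T/(4D^2n^2)$. Let $M$ be the maximum of $|p\circ\gamma|$ on $[0,T]$. Markov's inequality gives $|(p\circ\gamma)'|\le2D^2n^2M/T$ there, so $p\circ\gamma$ varies by at most $M/2$ on $[0,t_0]$. Hence $|p(\gamma(t))|\ge M/2\ge|p(x)|/2$ for some $t\in[t_0,T]$.

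With $\sigma=ct_0^\mu$, the ball $\Ba(\gamma(t),\sigma)$ lies in $E\cap\Ba(x,\rho)$. Let $M'\ge|p(x)|/2$ be the supremum of $|p|$ over this ball. The inequality of \citet{K:28} gives $|\nabla p|\le n^2M'/\sigma$ on it. So it contains a ball $\Ba'$ of radius $\sigma/(4n^2)$ on which $|p|\ge M'/2$, and
\[
\int_{\Ba(x,\rho)}p^2\,dm\ge\frac1{16}\,p(x)^2\,m(\Ba').
\]
Small negative powers of a nonzero polynomial are locally integrable, and hence so is $\varrho^{-\e}$ for some $\e>0$. H\"older's inequality gives $m(\Ba')\ge C^{-1}\operatorname{vol}(\Ba')^{1+1/\e}$, with $C$ depending only on $K$ and $\varrho$. The radius of $\Ba'$ is at least a constant times a fixed power of $\rho/n$, and \ref{M3} follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem[Bakry and \'Emery(1985)]{BE:85}
D.~Bakry and M.~\'Emery. Diffusions hypercontractives. In \emph{S\'eminaire de Probabilit\'es XIX}, pages 177--206. Springer, 1985.

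\bibitem[Bass and Perkins(2003)]{BP:03}
R.~F. Bass and E.~A. Perkins. Degenerate stochastic differential equations with H\"older continuous coefficients and super-Markov chains. \emph{Trans. Amer. Math. Soc.}, 355:373--405, 2003.

\bibitem[Bergman(1950)]{B:50}
S.~Bergman. \emph{The Kernel Function and Conformal Mapping}. American Mathematical Society, 1950.

\bibitem[Bony(1969)]{B:69}
J.-M. Bony. Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es. \emph{Ann. Inst. Fourier}, 19:277--304, 1969.

\bibitem[Bru(1991)]{B:91}
M.-F. Bru. Wishart processes. \emph{J. Theoret. Probab.}, 4:725--751, 1991.

\bibitem[Cuchiero et~al.(2012)]{CKT:12}
C.~Cuchiero, M.~Keller-Ressel, and J.~Teichmann. Polynomial processes and their applications to mathematical finance. \emph{Finance Stoch.}, 16:711--740, 2012.

\bibitem[Cuchiero et~al.(2019)]{CLS:19}
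C.~Cuchiero, M.~Larsson, and S.~Svaluto-Ferro. Probability measure-valued polynomial diffusions. \emph{Electron. J. Probab.}, 24, 2019.

\bibitem[Cycon et~al.(1987)]{CFKS:87}
H.~L. Cycon, R.~G. Froese, W.~Kirsch, and B.~Simon. \emph{Schr\"odinger Operators}. Springer, 1987.

\bibitem[Dawson and Perkins(2006)]{DP:06}
D.~A. Dawson and E.~A. Perkins. On the uniqueness problem for catalytic branching networks and other singular diffusions. \emph{Illinois J. Math.}, 50:323--383, 2006.

\bibitem[Epstein and Mazzeo(2013)]{EM:13}
C.~L. Epstein and R.~Mazzeo. \emph{Degenerate Diffusion Operators Arising in Population Biology}. Princeton University Press, 2013.

\bibitem[Ethier(1976)]{E:76}
S.~N. Ethier. A class of degenerate diffusion processes occurring in population genetics. \emph{Comm. Pure Appl. Math.}, 29:483--493, 1976.

\bibitem[Ethier and Kurtz(1986)]{EK:86}
S.~N. Ethier and T.~G. Kurtz. \emph{Markov Processes: Characterization and Convergence}. Wiley, 1986.

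\bibitem[Fichera(1960)]{F:60}
G.~Fichera. On a unified theory of boundary value problems for elliptic-parabolic equations of second order. In \emph{Boundary Problems in Differential Equations}, pages 97--120. University of Wisconsin Press, 1960.

\bibitem[Filipovi\'c and Larsson(2016)]{FL:16}
D.~Filipovi\'c and M.~Larsson. Polynomial diffusions and applications in finance. \emph{Finance Stoch.}, 20:931--972, 2016.

\bibitem[Guasoni and Mayerhofer(2026)]{GM:26}
P.~Guasoni and E.~Mayerhofer. Stochastic differential equations on the simplex. arXiv:2611.27309, 2026.

\bibitem[Kallsen and Kr\"uhner(2020)]{KK:20}
J.~Kallsen and P.~Kr\"uhner. On uniqueness of solutions to martingale problems --- counterexamples and sufficient criteria. \emph{Electron. J. Probab.}, 25:1--33, 2020.

\bibitem[Kellogg(1928)]{K:28}
O.~D. Kellogg. On bounded polynomials in several variables. \emph{Math. Z.}, 27:55--64, 1928.

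\bibitem[Kohn and Nirenberg(1967)]{KN:67}
J.~J. Kohn and L.~Nirenberg. Degenerate elliptic-parabolic equations of second order. \emph{Comm. Pure Appl. Math.}, 20:797--872, 1967.

\bibitem[Le~Bris and Lions(2008)]{LL:08}
C.~Le~Bris and P.-L. Lions. Existence and uniqueness of solutions to Fokker--Planck type equations with irregular coefficients. \emph{Comm. Partial Differential Equations}, 33:1272--1317, 2008.

\bibitem[Masson and McClary(1972)]{MM:72}
D.~Masson and W.~K. McClary. Classes of $C^\infty$ vectors and essential self-adjointness. \emph{J. Funct. Anal.}, 10:19--32, 1972.

\bibitem[Mayerhofer et~al.(2011)]{MPS:11}
E.~Mayerhofer, O.~Pfaffel, and R.~Stelzer. On strong solutions for positive definite jump diffusions. \emph{Stochastic Process. Appl.}, 121:2072--2086, 2011.

\bibitem[Nussbaum(1965)]{N:65}
A.~E. Nussbaum. Quasi-analytic vectors. \emph{Ark. Mat.}, 6:179--191, 1965.

\bibitem[Oleinik and Radkevich(1973)]{OR:73}
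O.~A. Oleinik and E.~V. Radkevich. \emph{Second Order Equations with Nonnegative Characteristic Form}. Plenum Press, 1973.

\bibitem[Paw{\l}ucki and Ple\'sniak(1986)]{PP:86}
W.~Paw{\l}ucki and W.~Ple\'sniak. Markov's inequality and $C^\infty$ functions on sets with polynomial cusps. \emph{Math. Ann.}, 275:467--480, 1986.

\bibitem[Stroock and Varadhan(1979)]{SV:79}
D.~W. Stroock and S.~R.~S. Varadhan. \emph{Multidimensional Diffusion Processes}. Springer, 1979.

\end{thebibliography}

\end{document}
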